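\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[shortlabels]{enumitem}
\usepackage{hyperref}
\usepackage[marginratio=1:1,totalwidth=15.75cm,totalheight=22.275cm]{geometry}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{question}[thm]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\Ch}{\widehat{\mathbb{C}}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\D}{\mathbb{D}}
\newcommand{\dA}{\,\mathrm dA}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\diam}{\operatorname{diam}}
\newcommand{\Area}{\operatorname{Area}}
\newcommand{\id}{\operatorname{id}}
\renewcommand{\subset}{\subseteq}

\begin{document}

\title{Absence of positive-area hedgehogs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that the boundary of a hedgehog has zero area, for every rational map of degree at least two and every transcendental entire function with finitely many singular values. At a Cremer point, the whole hedgehog has zero area. The statement was known for quadratic polynomials and is false for general holomorphic germs. No arithmetic condition on the rotation number is needed.

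The proof applies Ye's hyperbolic area method, in the local form due to Prochorov, Rempe and Waterman, to iterates that are close to the identity.
\end{abstract}

\maketitle

\section{Introduction}

Let $f$ be holomorphic near $0$, with $f(0)=0$ and $f'(0)=e^{2\pi i\alpha}$, where $\alpha$ is irrational. If $f$ is conjugate to a rotation near $0$, then $0$ is a \emph{Siegel point}; otherwise it is a \emph{Cremer point}. See~\cite{Mil06} for background. P\'erez-Marco~\cite{PM97} discovered that in both cases there are nontrivial connected invariant sets through $0$. We call a compact connected set $H\supsetneq\{0\}$ a \emph{hedgehog} of $f$ if
\begin{enumerate}[(1)]
\item $\Ch\setminus H$ is connected;
\item $f$ is univalent on a neighbourhood of $H$; and
\item $f(H)=H$.
\end{enumerate}
(Such sets are also called \emph{Siegel compacta}, the word hedgehog then being reserved for those that do not come from a linearisation domain.) Every neighbourhood of $0$ contains a hedgehog. If $f$ is rational or entire, then the interior of $H$ lies in the Fatou set, so $\partial H$ contains the part of $H$ that belongs to the Julia set.

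Biswas~\cite{Bis16} constructed germs with a Cremer point whose hedgehog has positive area. His maps are limits of an infinite sequence of approximations, and it is natural to ask whether anything similar occurs in finite-dimensional families. An entire function has \emph{finite type} if it has finitely many singular values.

\begin{question}[Hedgehogs of positive area]\label{q}
Can a nonlinear rational map, or a transcendental entire function of finite type, have a hedgehog whose boundary has positive area?
\end{question}

For quadratic polynomials the answer is negative, because the part of a hedgehog in the Julia set lies in the postcritical set, and the latter has zero area. Cheraghi~\cite{Che13,Che19} proved this for rotation numbers of high type, using near-parabolic renormalisation. Lim~\cite{Lim26a} recently treated all rotation numbers, within the theory of neutral renormalisation that originates in~\cite{DL22}. The pseudo-Siegel bounds of~\cite{DL22} have since been extended to polynomials of higher degree by Dudko, Luo and Zhang~\cite{DLZ26}, who deduce that the Brjuno condition is optimal for polynomials. We know of no answer to Question~\ref{q} for general rational or entire functions. It is the hedgehog case of a question of Lim~\cite[Question~J]{Lim26b}, who asks, for these same classes of maps, whether every forward-invariant measurable subset of the Julia set on which the map is injective has zero area.

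A new tool for such problems is the proof by Ye~\cite{Ye26} of Sullivan's no wandering domains theorem, which rests on the fact that each puncture of a sphere contributes $2\pi$ to its hyperbolic area. Prochorov, Rempe and Waterman~\cite{PRW26} localised this argument by testing a subharmonic function against a cutoff. They excluded bounded-orbit wandering domains, as well as positive-area wandering sets on whose orbit the map is injective; see also~\cite{DPU26,Lim26b,Pet26}. These results concern wandering sets, and do not apply to a hedgehog, on which the dynamics is recurrent. Nevertheless, the method behind them can be used to answer Question~\ref{q}.

\begin{thm}[No hedgehogs of positive area]\label{thm:main}
Let $f$ be a rational map of degree at least two, or a transcendental entire function of finite type, and let $H$ be a hedgehog of $f$. Then $\partial H$ has zero area. If $0$ is a Cremer point, then $H$ has zero area.
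\end{thm}

The theorem applies to periodic points by passing to an iterate. It shows, for example, that if a Siegel disc of such a map is bounded by a Jordan curve without critical points (and is bounded, in the entire case), then this curve has zero area. It also shows that the germs of Biswas are not quasiconformally conjugate to germs of such maps. Theorem~\ref{thm:main} is a consequence of the following geometric statement. For quadratic polynomials of high type, porosity at a sequence of scales is also the route taken in~\cite{Che13,Che19}.

\begin{thm}[Porosity]\label{thm:porous}
Let $f$ and $H\subset\C$ be as in Theorem~\ref{thm:main}. There is $\kappa>0$ such that, for every $z\in H\setminus\{0\}$, there are arbitrarily small $r>0$ for which $B(z,r)\setminus\partial H$ contains a disc of radius $\kappa r$. If $0$ is a Cremer point, then $H=\partial H$.
\end{thm}

The idea of the proof is as follows. Let $q_n$ be the denominators of the continued fraction convergents. Near $H$, the displacement $\beta_n=f^{-q_n}-\id$ behaves like a vector field, and $H$ is surrounded by a curve that follows this vector field and has $H$ always on the same side. So a gap in $H$ opens up wherever this curve crosses a disc on which $\beta_n$ has almost constant direction. For a general germ, the direction of $\beta_{n+1}$ may oscillate arbitrarily fast on the scale of $\lvert\beta_n\rvert$, and the gaps may be arbitrarily thin.

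In our setting, the complement of the singular values of $f^q$ has hyperbolic area $O(q)$. Following~\cite{PRW26}, we use a cutoff to turn this into a bound of order $q$ for the Riesz mass of a subharmonic function, which here measures the distance from $f^{-q}$ to the identity. For $q=q_{n+1}$, the dynamics produces $q$ essentially disjoint copies of each disc of radius $\lvert\beta_n\rvert$. Each copy can therefore carry only a bounded amount of oscillation.

We do not settle Lim's question in general. In particular, we say nothing about invariant continua that contain critical points.

\subsection*{Statement on the use of generative AI}
This paper, including its proofs, was produced by a generative AI system. It has not been refereed or formally verified.

\section{Preliminaries}

\subsection*{Basic notation}
The Euclidean disc with centre $z$ and radius $r$ is denoted $B(z,r)$, and $x_+=\max(x,0)$. The letter $C$ denotes constants that may change from line to line and may depend on $f$ and $H$, but not on $n$ or $q$. We write $A\asymp B$ if $A/C\le B\le CA$, and $A\sim B$ if $A/B\to1$ as $n\to\infty$. Such limits, and all terms $o(1)$, are uniform in the points and iterates under consideration. Near a hedgehog, $f^{-1}$ is the inverse of the univalent restriction of $f$.

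\subsection*{Hyperbolic geometry}
We write $\rho_X$ for the density of the hyperbolic metric, of curvature $-1$, of a domain $X$. We use Pick's theorem and Koebe's theorems freely. If $P\subset\C$ is finite and $\#P\geq2$, then the Gauss--Bonnet theorem gives
\begin{equation}\label{eq:GB}
\int_{\C\setminus P}\rho_{\C\setminus P}^2\dA=2\pi(\#P-1).
\end{equation}
If $D$ is a bounded simply connected domain and $G$ is a Green function of $D$, then
\begin{equation}\label{eq:green}
\lvert\nabla G\rvert=\rho_D\sinh G,\qquad \rho_D\asymp1/\dist(\cdot,\partial D).
\end{equation}
Green functions are extended by zero outside their domain.

\subsection*{Subharmonic functions}
The Riesz measure of a subharmonic function $v$ is $\mu_v=\Delta v$. We use the following consequence of Beurling's projection theorem~\cite{GM05}. Suppose that $u\le1$ is subharmonic on $B(z,r)$, and that $u\le0$ on a connected set joining $\overline{B(z,\delta)}$ to $\partial B(z,r)$, where $\delta\le r/2$. Then
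\begin{equation}\label{eq:beurling}
u(z)\le\min\bigl(1-c_0,\;C\sqrt{\delta/r}\bigr),
\end{equation}
where $c_0>0$ and $C$ are absolute constants.

\subsection*{Circle diffeomorphisms}
Let $g\colon\R\to\R$ be a real-analytic diffeomorphism with $g(x+1)=g(x)+1$ and irrational rotation number. Let $p_n/q_n$ be the convergents of the rotation number, and set $g_n=g^{q_n}-p_n$. Exactly one of $g_n(x)$ and $g_n^{-1}(x)$ exceeds $x$. Which one it is does not depend on $x$, and alternates with $n$. We denote it by $x+\ell_n(x)$, and set $M_n=\max\ell_n$.

The following facts are standard. The first two are part of Denjoy's theory~\cite{Her79}, and the third is due to Yoccoz~\cite{Yoc84}.

\begin{lem}\label{lem:real}
Let $n$ be large, let $x\in\R$ and write $x_j=g^j(x)$.
\begin{enumerate}[(1)]
\item We have $\ell_{n+1}<\ell_n$ and $M_n\to0$.
\item\label{it:disjoint} Modulo $1$, the intervals $[x_j,x_j+\ell_n(x_j)]$, $0\le j<q_{n+1}$, have disjoint interiors, and every point is within $3\ell_n(x_j)$ of one of these $x_j$. Also $(g^j)'(x)\,\ell_n(x)\asymp\ell_n(x_j)$ for $0\le j\le q_{n+1}$.
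\item\label{it:yoccoz} We have $\lvert g_n'-1\rvert\le CM_n^{1/2}$, and $\lvert(\log(g^j)')'(x)\rvert\le CM_n^{1/2}/\ell_n(x)$ for $0\le j\le q_{n+1}$.
\end{enumerate}
\end{lem}

In particular, $\ell_n'=o(1)$ and
\begin{equation}\label{eq:length}
\int_0^1\frac{\mathrm dx}{\ell_n(x)}\asymp q_{n+1}.
\end{equation}
We also need a version of the Denjoy--Yoccoz lemma~\cite{Yoc02,PM20} for the holomorphic extension of $g$.

\begin{lem}\label{lem:DY}
Fix $R\geq1$. For $x\in\R$, $\lvert j\rvert\le q_{n+1}$ and complex $w$ with $\lvert w\rvert\le R$,
\[
g^j(x+\ell_n(x)w)=g^j(x)+\ell_n(g^j(x))\,w\,(1+o(1)).
\]
\end{lem}

\begin{proof}
Replacing $g$ by $g^{-1}$ if necessary, we may assume that $j\geq0$. Let $z=x+\ell_n(x)w$ with $w\ne0$, and write $z_i=g^i(z)$, $x_i=g^i(x)$ and $d_i=(g^i)'(x)$. Suppose inductively that $\lvert z_i-x_i\rvert\le2d_i\lvert z-x\rvert$ for $i<j$. By Taylor's formula,
\[
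\frac{d_{i+1}}{z_{i+1}-x_{i+1}}=\frac{d_i}{z_i-x_i}-\frac{d_i}2\,\frac{g''(x_i)}{g'(x_i)}+O(d_i\lvert z_i-x_i\rvert).
\]
Sum over $i<j$. The middle terms add up to $-\frac12(\log(g^j)')'(x)$. By Lemma~\ref{lem:real}, the errors add up to $O(RM_n/\ell_n(x))$. Hence
\[
z_j-x_j=d_j(z-x)\bigl(1+O(RM_n^{1/2}+R^2M_n)\bigr),
\]
which completes the induction when $n$ is large. For $w=1$ we have $z_j-x_j=\ell_n(x_j)$, so $d_j\ell_n(x)\sim\ell_n(x_j)$.
\end{proof}

\section{Uniform energy estimates for iterates close to the identity}\label{sec:energy}

This section contains the only part of the argument that uses the global nature of $f$. Let $f$ and $H$ be as in Theorem~\ref{thm:main}. If $f$ is rational, then $0$ has a preimage other than itself, and we conjugate so that $f(\infty)=0$; then $H\subset\C$.

Let $q\geq1$ and $F=f^q$. Let $P$ consist of $0$, $1$ and the finite singular values of $F$, and set $X=\C\setminus P$. Then $\#P\le Cq$, and every branch of $F^{-1}$ continues analytically, with finite values, along every path in $X$.

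Our plan is to follow the branch $f^{-q}$ away from $H$ until it ceases to be close to the identity. We shall see that this can only happen on a scale at which $X$ has definite hyperbolic size. So~\eqref{eq:GB} limits the size of the region where it happens, and a cutoff supported there controls the branch everywhere inside.

Let $\gamma$ be a branch of $F^{-1}$ that is holomorphic near $y\in\C$, and let $s$ be its radius of convergence at $y$. Then $s<\infty$, and $\gamma$ is univalent on $B(y,s)$. We say that $\gamma$ is \emph{close to the identity at $y$} if
\begin{equation}\label{eq:v}
v:=\frac12\log\Bigl(\frac{\lvert\gamma(y)-y\rvert^2}{s^2}+\lvert\gamma'(y)-1\rvert^2\Bigr)<\log\frac1{10}.
\end{equation}
There is at most one such branch. Indeed, suppose that $\gamma_1$ and $\gamma_2$ are two, with radii $s_1\geq s_2$. Then $\lvert\gamma_1(y)-\gamma_2(y)\rvert<s_1/5$, so $\gamma_2(y)\in\gamma_1(B(y,s_1))$ by Koebe's $1/4$-theorem. As $F$ is injective on the latter set, $\gamma_1=\gamma_2$.

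Let $E$ be the set of points at which such a branch exists. Then $E$ is open, and we obtain a holomorphic function $\gamma$ and functions $s$ and $v$ on $E$.

\begin{thm}[Energy of the displacement]\label{thm:energy}
There are $c\in(0,1/10)$ and $C>0$, depending only on $f$ and $H$, with the following property. Suppose that $H\subset E$, that $\gamma=f^{-q}$ near $H$, and that $v<\log c$ on $H$. Let $\Omega$ be the component of $\{y\in E\colon v(y)<\log c\}$ that contains $H$. Then:
\begin{enumerate}[(1)]
\item\label{it:energy} For every $a\in\R$,
\[
\int_{\Omega\cap\{a<v<a+1\}}\lvert\nabla v\rvert^2\dA\le Cq.
\]
\item\label{it:invariant} If $y\in\Omega$ and $0\le j\le q$, then $y'=f^{q-j}(\gamma(y))$ belongs to $E$, and $v(y')\le v(y)+C$.
\end{enumerate}
\end{thm}

We begin with the basic properties of $v$.

\begin{lem}\label{lem:subharmonic}
The function $v$ is subharmonic on $E$. Moreover, $e^v$ is locally Lipschitz, with $\lvert\nabla e^v\rvert\le5/s$.
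\end{lem}

\begin{proof}
Let $y\in E$, and let $p$ be a singular point of $\gamma$ on its circle of convergence at $y$. For $y'$ near $y$, we have $s(y')\le\lvert y'-p\rvert$, with equality at $y'=y$. Since $s$ is continuous, $-\log s$ is subharmonic. Thus $2v$ is the logarithm of a sum of two functions with subharmonic logarithms, and so is subharmonic. The last claim holds because $s$ is locally $1$-Lipschitz and $\lvert\gamma''\rvert\le4\lvert\gamma'\rvert/s$.
\end{proof}

The next lemma will show that $\gamma$ cannot be close to the identity all the way around a tiny cluster of its own singularities. Its proof for rational maps is the familiar argument for the uniform perfectness of Julia sets.

\begin{lem}\label{lem:fill}
There is $m>0$, independent of $q$, with the following property. Let $\gamma$ be a holomorphic branch of $F^{-1}$ on a domain $W\supset H$, with $\gamma=f^{-q}$ near $H$. Let $A\subset W$ be a round annulus of modulus at least $m$, with core circle $S$. Then $F$ maps the inside of $\gamma(S)$ conformally onto a component of $\Ch\setminus S$.
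\end{lem}

\begin{proof}
If $f$ is entire, this follows from the argument principle, since $F$ is injective on $\gamma(S)$.

Suppose that $f$ is rational. Let $H'$ be the component of $f^{-1}(H)$ containing $\infty$; it is a nontrivial continuum disjoint from $H$. For $1\le k\le q$, the map $\gamma_k=f^{q-k}\circ\gamma$ is a branch of $f^{-k}$ on $W$. It omits $H'$, since $\gamma_k(w)\in f^{-1}(H)$ implies $w\in H$, and hence $\gamma_k(w)\in H$. By Pick's theorem, the Jordan curves $S_k=\gamma_k(S)$ have spherical diameter $O(1/m)$. As $f$ is Lipschitz, so does $S_0=S$.

For large $m$, each $S_k$ therefore bounds one small disc $U_k$. The set $f(U_k)$ is also small, and its boundary lies in $S_{k-1}$, so $f(U_k)=U_{k-1}$. The map $f\colon U_k\to U_{k-1}$ is conformal, because $f$ is injective on $S_k$. Finally, $U_q$ is the bounded side of $\gamma(S)$, since the other side contains $H'$.
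\end{proof}

\begin{lem}[Comparison with the hyperbolic metric]\label{lem:compare}
There is $c_1>0$ such that the following hold for all sufficiently small $c$, independently of $q$. Under the hypotheses of Theorem~\ref{thm:energy}, for every $y\in\Omega$,
\begin{enumerate}[(1)]
\item\label{it:disc} $B(y,s(y)/2)\subset E$, and $\lvert\gamma-\id\rvert\le s(y)/10$ on this disc;
\item\label{it:thick} $s(y)\rho_X(y)\geq c_1$, provided that $y\in X$.
\end{enumerate}
\end{lem}

\begin{proof}
First observe that $s(y)\le C\diam\Omega$. Indeed, suppose that $\diam\Omega\le s/20$, where $s=s(y)$. Then $f$ is injective on $\gamma(B(y,s))\supset B(y,s/10)\supset B(0,s/20)$. So $s$ is bounded in terms of $f$, while $\diam\Omega\geq\diam H$.

If the lemma fails, then there is a sequence of examples with $c\to0$ in which~\ref{it:disc} fails or $s(y)\rho_X(y)\to0$. We suppress the index, and make an affine change of coordinate so that $y=0$ and $s(y)=1$. The branches $\gamma$ are univalent on $\D$, with $\gamma(0)\to0$ and $\gamma'(0)\to1$, so they form a normal family. By our first observation, $\lvert\gamma'-1\rvert<c$ on a path of definite diameter starting at $0$. Hence $\gamma\to\id$ locally uniformly on $\D$, and~\ref{it:disc} eventually holds.

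So $\rho_X(0)\to0$. Pass to a subsequence along which the sets $P\cup\{\infty\}$ converge in the Hausdorff metric. The limit has at most one finite point, as otherwise $\rho_X(0)$ would be bounded below by Pick's theorem. Since $\gamma$ has a singular point on $\partial\D$, which belongs to $P$, there is exactly one such point $p$, and $\lvert p\rvert=1$.

Let $U\ni0$ be a Jordan domain with $\overline U\subset\C\setminus\{p\}$. Eventually $\gamma$ continues univalently to $U$, and by normality these continuations tend to the identity. So every compact subset of $U$ eventually lies in $E$. Fix $L>2$ so large that the annulus $A=\{1/L<\lvert w-p\rvert<L\}$ has modulus at least $m$. Covering $\overline A$ by finitely many such compact sets, we see that eventually $A\subset E$, and that $\gamma\to\id$ on $A$.

Apply Lemma~\ref{lem:fill} to the component of $E$ that contains $H$ and $A$. Since $\gamma$ is close to the identity on $A$, the function $F$ maps the inside of $\gamma(S)$ onto the inside of $S$. Thus $\gamma$ extends holomorphically to $B(p,L)\supset\overline\D$. This contradicts $s(y)=1$.
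\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:energy}]
We claim that $\overline\Omega$ is a compact subset of $E$. For fixed $q$, we have $s(y)=O(\lvert y\rvert)$ and $\rho_X(y)=o(1/\lvert y\rvert)$ as $y\to\infty$. So $\Omega$ is bounded by Lemma~\ref{lem:compare}\ref{it:thick}. If $y_k\in\Omega$ and $y_k\to y$, then a subsequence of $\gamma(y_k)$ converges to a finite point, at which $F'\neq0$. The corresponding branch of $F^{-1}$ satisfies~\eqref{eq:v} at $y$, which proves the claim. In particular, $v=\log c$ on $\partial\Omega$.

For $a\le\log c-1$, consider the cutoff function
\[
\chi_a=\min\bigl(1,(a+1-v)_+\bigr)\quad\text{on }\Omega,\qquad\chi_a=0\quad\text{elsewhere}.
\]
It is Lipschitz, has compact support in $E$, and equals $1$ near the points of $\Omega$ where $v=-\infty$. Integration by parts gives
\[
\int_{\Omega\cap\{a<v<a+1\}}\lvert\nabla v\rvert^2\dA=-\int\nabla\chi_a\cdot\nabla v\dA=\int\chi_a\,\mathrm d\mu_v .
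\]
The right-hand side increases with $a$. So it suffices to prove~\ref{it:energy} for $a=\log c-1$; larger values of $a$ give smaller domains of integration. For this value of $a$, Lemmas~\ref{lem:subharmonic} and~\ref{lem:compare} show that $\lvert\nabla v\rvert\le C/s\le C\rho_X$ almost everywhere on the domain of integration. By~\eqref{eq:GB}, the integral is at most $C\cdot\#P\le Cq$.

To prove~\ref{it:invariant}, let $s=s(y)$, and consider $h=f^{q-j}\circ\gamma$ on $B(y,s/2)\subset E$. This is a branch of $f^{-j}$. It has no poles: a pole could only lie at $f^j(\infty)=0$, but $\gamma(0)=0$. By Lemma~\ref{lem:compare}\ref{it:disc}, $\tilde\gamma=h\circ\gamma\circ h^{-1}$ is defined on
\[
h(B(y,s/4))\supset B(y',\lvert h'(y)\rvert s/16),
\]
and it is a branch of $F^{-1}$. By Koebe's distortion theorem,
\[
\lvert\tilde\gamma(y')-y'\rvert\le C\lvert h'(y)\rvert\,\lvert\gamma(y)-y\rvert,\qquad
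\lvert\tilde\gamma'(y')-1\rvert=\Bigl\lvert\frac{h'(\gamma(y))}{h'(y)}\gamma'(y)-1\Bigr\rvert\le Ce^{v(y)},
\]
where $C$ is absolute. If $c$ is small enough, then $\tilde\gamma$ is close to the identity at $y'$, and~\ref{it:invariant} follows.
\end{proof}

\section{Porosity of hedgehogs for locally defined functions}\label{sec:local}

In this section $H\subset\C$ is a hedgehog of an arbitrary holomorphic function $f$ defined near $H$. Let $\varphi\colon\Ch\setminus\overline\D\to\Ch\setminus H$ be conformal with $\varphi(\infty)=\infty$, and set $\Psi(\zeta)=\varphi(e^{-2\pi i\zeta})$ for $\operatorname{Im}\zeta>0$. By~\cite[Theorem~2]{PM97}, there is an analytic circle diffeomorphism $g$, with rotation number $-\alpha$, such that $f\circ\Psi=\Psi\circ g$ near the real axis. We use the notation of Lemma~\ref{lem:real} for $g$, and always assume that $n$ is large. For $t>0$, define
\[
D_n(t)=H\cup\Psi\bigl(\{x+iy\colon0<y<t\ell_n(x)\}\bigr).
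\]
This is a Jordan domain with analytic boundary; the boundary is one of the \emph{quasi-invariant curves} of P\'erez-Marco~\cite{PM20}. We have $D_{n+1}(t)\subset D_n(t)$ and $\bigcap_nD_n(t)=H$. By Lemma~\ref{lem:DY}, for fixed $t$ and $\lvert j\rvert\le q_{n+1}$,
\begin{equation}\label{eq:invariance}
f^j\text{ is univalent on }D_n(t),\quad\text{and}\quad f^j(D_n(t))\subset D_n(t+o(1)).
\end{equation}

Set $\beta_n=f^{-q_n}-\id$ and $b_n=\lvert\beta_n\rvert$. Let $t$ be fixed, $\zeta=x+it\ell_n(x)$ and $z=\Psi(\zeta)\in\partial D_n(t)$. The map $\Psi$ is univalent on $B(\zeta,t\ell_n(x))$. So Lemma~\ref{lem:DY} and Koebe's theorem give, for $t$ large,
\begin{equation}\label{eq:boundary}
\begin{aligned}
\beta_n(z)&=\sigma_n\ell_n(x)\Psi'(\zeta)\,(1+\varepsilon_1),\\
\beta_{n+1}(z)&=-\sigma_n\ell_n(x)\Psi'(\zeta)\Bigl(\frac{\ell_{n+1}(x)}{\ell_n(x)}+\varepsilon_2\Bigr),
\end{aligned}
\end{equation}
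where $\sigma_n=\pm1$ and $\varepsilon_1,\varepsilon_2=O(1/t)+o(1)$. Fix $T\geq100$ so large that $\lvert\varepsilon_1\rvert,\lvert\varepsilon_2\rvert\le1/200$ for each fixed $t\geq T$ and all large $n$. Define
\[
D_n=D_n(2T),\qquad\Gamma_n=\partial D_n(T).
\]
Let $G_n$ be the Green function of $D_n$ with pole at $0$, and set
\[
\Xi_n=2\beta_n\,\frac{\partial G_n}{\partial z}.
\]
Since $\beta_n(0)=0$, the function $\Xi_n$ is holomorphic on $\overline{D_n}$.

\begin{lem}\label{lem:inside}
\begin{enumerate}[(1)]
\item\label{it:small} There is an absolute constant $C$ such that, for each fixed $t\geq T$, large $n$ and $k\in\{n,n+1\}$,
\[
\lvert\beta_k\rvert\le\frac Ct\dist(\cdot,\partial D_n(2t))\quad\text{and}\quad\lvert\beta_k'\rvert\le\frac Ct\qquad\text{on }D_n(t).
\]
\item\label{it:sector} The function $\Xi_n$ has no zeros on $\overline{D_n}$, and there is a sign $\varsigma_n=\pm1$ such that $\lvert\arg\Xi_n-\varsigma_n\pi/2\rvert\le1/50$ on $\overline{D_n}$.
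\item\label{it:ratio} On $\overline{D_n}$, the quotient $\beta_{n+1}/\beta_n$ is within distance $1/50$ of $[-1,0]$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $z=\Psi(\zeta)\in\partial D_n(t)$ be as above, and set $r=\ell_n(x)\lvert\Psi'(\zeta)\rvert$. The set $\Psi(B(\zeta,t\ell_n(x)/2))\subset D_n(2t)$ contains $B(z,tr/8)$, and $\lvert\beta_k\rvert\le Cr$ on it. By Cauchy's estimate, both inequalities in~\ref{it:small} hold on $\partial D_n(t)$. They extend to $D_n(t)$ by the maximum principle, applied to $\beta_k'$ and to $\beta_k(z)/(z-w)$ for $w\notin D_n(2t)$.

The vector $\Psi'(\zeta)(1+it\ell_n'(x))$ is tangent to $\partial D_n(t)$. So, by~\eqref{eq:boundary}, the values of $\Xi_n$ on $\partial D_n$ lie in a compact subset of the sector described in~\ref{it:sector}. Since this sector is convex,~\ref{it:sector} follows. In particular, the only zero of $\beta_n$ in $\overline{D_n}$ is a simple one at $0$. So $\beta_{n+1}/\beta_n$ is holomorphic, and~\ref{it:ratio} follows from~\eqref{eq:boundary} in the same way.
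\end{proof}

For $z\in\overline{D_n}\setminus\{0\}$, we write
\[
B_n(z,L)=B(z,Lb_n(z)).
\]
Since $t$ in Lemma~\ref{lem:inside}\ref{it:small} can be arbitrarily large, $b_n\to0$ uniformly on $\overline{D_n}$. Moreover, for fixed $L$, $w\in B_n(z,L)$ and $\lvert j\rvert\le q_{n+1}$,
\begin{equation}\label{eq:affine}
\beta_n(w)\sim\beta_n(z)\qquad\text{and}\qquad(f^j)'(w)\sim\frac{\beta_n(f^j(z))}{\beta_n(z)}.
\end{equation}
The second relation follows from~\eqref{eq:invariance}, Koebe's theorem and the identity $\beta_n(f^j(z))=f^j(z+\beta_n(z))-f^j(z)$. Thus $b_n$ is a unit of length that is almost constant locally, and almost preserved by the iterates in question.

\begin{lem}\label{lem:Green}
Let $q=q_{n+1}$. Then:
\begin{enumerate}[(1)]
\item\label{it:outer} $G_n\le C/q$ outside $D_n(T)$;
\item\label{it:gradient} $\lvert\Xi_n\rvert=b_n\lvert\nabla G_n\rvert\asymp1/q$ on $D_n(T)\setminus\{0\}$;
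\item\label{it:Ginv} $G_n\circ f^j-G_n=o(1/q)$ on $\overline{D_n}\setminus\{0\}$, for $\lvert j\rvert\le q$.
\end{enumerate}
\end{lem}

\begin{proof}
Let $a=\max_{\Gamma_n}G_n$, so that $G_n\le a$ outside $D_n(T)$. By~\eqref{eq:beurling}, applied to $G_n\circ\Psi$, we have $G_n=o(a)$ outside $D_n(2T-o(1))$. The function $G_n\circ f^j-G_n$ is harmonic on the set of $z\in D_n$ with $f^j(z)\in D_n$. By~\eqref{eq:invariance}, it is $o(a)$ on the boundary of this set and on the rest of $\overline{D_n}$. Hence it is $o(a)$ throughout $\overline{D_n}$.

So $G_n\sim a$ along the first $q$ iterates of a point of $\Gamma_n$ at which $G_n=a$. By Lemma~\ref{lem:real}\ref{it:disjoint}, Lemma~\ref{lem:DY} and Harnack's inequality in the coordinate $\zeta$, it follows that $G_n\geq a/2$ on all of $\Gamma_n$.

On $\Gamma_n$, Koebe's theorem and~\eqref{eq:boundary} give $\dist(\cdot,\partial D_n)\asymp b_n$. So $\lvert\Xi_n\rvert\asymp\sinh G_n$ there, by~\eqref{eq:green}. The integral of $2(\partial G_n/\partial z)\,\mathrm dz=\Xi_n\,\mathrm dz/\beta_n$ over $\Gamma_n$ has modulus $2\pi$. By~\eqref{eq:boundary} and Lemma~\ref{lem:inside}\ref{it:sector}, the argument of the integrand is almost constant. Hence
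\[
\int_0^1\sinh G_n\bigl(\Psi(x+iT\ell_n(x))\bigr)\frac{\mathrm dx}{\ell_n(x)}\asymp1.
\]
By~\eqref{eq:length}, we conclude that $a\asymp1/q$ and that $\lvert\Xi_n\rvert\asymp1/q$ on $\Gamma_n$. The maximum principle for $\Xi_n$ and $1/\Xi_n$ completes the proof.
\end{proof}

The metric $q_{n+1}\lvert\nabla G_n\rvert\,\lvert\mathrm dz\rvert$ makes $D_n\setminus\{0\}$ a flat half-infinite cylinder, with circumference $2\pi q_{n+1}$ and height function $q_{n+1}G_n$. We call it the \emph{cylinder metric}. On $D_n(T)$ it is comparable to $\lvert\mathrm dz\rvert/b_n$. So, by~\eqref{eq:affine}, a path in $D_n(T)$ of bounded cylinder length that starts at $z$ stays in $B_n(z,L)$ for some bounded $L$, and $b_n\sim b_n(z)$ along it.

We say that $y\neq0$ is \emph{deep} (at level $n$) if $q_{n+1}G_n(y)\geq K$. By Lemma~\ref{lem:Green}, we can fix the constant $K$ so large that $B_n(f^j(y),20)\subset D_n(T)$ whenever $y$ is deep and $\lvert j\rvert\le q_{n+1}$.

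\begin{lem}\label{lem:necklace}
Let $y$ be deep, let $q=q_{n+1}$, and write $y_j=f^j(y)$ for $0\le j<q$. Then, for a constant $C_1$ independent of $y$ and $n$:
\begin{enumerate}[(1)]
\item\label{it:dense} every $z$ with $G_n(z)=G_n(y)$ is within cylinder distance $C_1$ of some $y_j$;
\item\label{it:overlap} no point belongs to more than $C_1$ of the discs $B_n(y_j,20)$.
\end{enumerate}
\end{lem}

\begin{proof}
The heights of the $y_j$ differ from that of $y$ by $o(1)$. The permutation $j\mapsto j'=j-q_n\pmod q$ is cyclic. If $j\geq q_n$, then $y_{j'}-y_j=\beta_n(y_j)$. Otherwise $f^{-q}(y_{j'})=f^{-q_n}(y_j)$, so $y_{j'}-y_j=\beta_n(y_j)-\beta_{n+1}(y_{j'})$. In both cases, by Lemma~\ref{lem:inside}\ref{it:ratio} and~\eqref{eq:affine}, the quotient $(y_{j'}-y_j)/\beta_n(y_j)$ is within $1/20$ of $[1,2]$.

By Lemma~\ref{lem:inside}\ref{it:sector} and Lemma~\ref{lem:Green}\ref{it:gradient}, each step from $y_j$ to $y_{j'}$ therefore moves around the cylinder by a distance comparable to $1$, and always in the same direction. After $q$ steps the chain closes up. So it winds around the cylinder at least once and at most $C$ times. Both claims follow.
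\end{proof}

Next we compare consecutive levels. Set $\tau_n=\max_{\partial D_{n+1}}G_n$.

\begin{lem}\label{lem:levels}
On $\C\setminus\{0\}$,
\[
G_n-\tau_n\le G_{n+1}\le(G_n-\tau_n)_++\frac C{q_{n+1}}.
\]
\end{lem}

\begin{proof}
The first inequality follows from the maximum principle. For the second, let $q=q_{n+1}$. Since $G_{n+1}\le G_n$, we may assume that $q\tau_n>K+2C_1$. Let $M$ be the maximum of $G_{n+1}$ on the curve $\{G_n=\tau_n\}$, attained at $z$ say. By the maximum principle on both sides of this curve,
\[
G_{n+1}\le(G_n-\tau_n)_++M.
\]

Choose $y\in\partial D_{n+1}$ with $G_n(y)=\tau_n$. By Lemma~\ref{lem:necklace}, some curve $f^j(\partial D_{n+1})$, $0\le j<q$, passes within cylinder distance $C_1$ of $z$. This curve surrounds $0$, so it leaves the cylinder disc of radius $2C_1$ about $z$. On the curve we have $G_{n+1}\le1/q$, by Lemma~\ref{lem:Green}\ref{it:Ginv} at level $n+1$. On the disc we have $G_{n+1}\le M+2C_1/q$. So~\eqref{eq:beurling} gives $M\le(1-c_0)(M+2C_1/q)+1/q$, and hence $M\le C/q$.
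\end{proof}

We can now isolate the one property that a general germ may lack.

\begin{thm}[Local criterion for porosity]\label{thm:local}
Suppose that there is $A\geq1$ such that, for all large $n$ and all deep points $y$,
\begin{equation}\label{eq:doubling}
\sup_{B_n(y,16)}\lvert\beta_{n+1}\rvert\le A\sup_{B_n(y,9)}\lvert\beta_{n+1}\rvert.
\end{equation}
Then the conclusions of Theorem~\ref{thm:porous} hold for $H$.
\end{thm}

\begin{proof}
We first show that there is $\kappa_0>0$ such that
\begin{equation}\label{eq:gap}
\parbox{0.8\textwidth}{if $y\in\partial D_{n+1}$ is deep at level $n$, then $B_n(y,3)\setminus H$ contains a disc of radius $\kappa_0b_n(y)$.}
\end{equation}
The holomorphic functions $\xi$ on $B(0,16)$ with $\lvert\xi\rvert\le A$ and $\sup_{B(0,9)}\lvert\xi\rvert=1$ form a compact family that does not contain $0$. So each of them is bounded below, by a uniform constant, on some circle about $0$ of radius between $1$ and $2$. Hence there are a uniform $\kappa_1\in(0,1)$ and a circle about $y$, of radius between $b_n(y)$ and $2b_n(y)$, with the following property: $\beta_{n+1}$ has no zeros, and its argument varies by at most $1/10$, on each disc of radius $\kappa_1b_n(y)$ centred on this circle.

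The set $\C\setminus D_{n+1}$ is connected, unbounded and contains $y$. So it meets the circle, in a point $y'$ say. Let $\omega$ be a unit vector such that $\arg(\omega/\beta_{n+1}(y'))$ is within $1$ of $\varsigma_{n+1}\pi/2$. On $D_{n+1}\cap B(y',\kappa_1b_n(y))$, the derivative of $G_{n+1}$ in the direction $\omega$ is
\[
\operatorname{Re}\frac{\omega\,\Xi_{n+1}}{\beta_{n+1}}<0,
\]
by Lemma~\ref{lem:inside}\ref{it:sector}. Thus the continuous function $t\mapsto G_{n+1}(y'+t\omega)$, $0\le t<\kappa_1b_n(y)$, vanishes at $0$ and is strictly decreasing wherever it is positive. So it vanishes identically. We have found a sector of opening $2$ and radius $\kappa_1b_n(y)$ that is disjoint from $D_{n+1}\supset H$. This proves~\eqref{eq:gap}.

Now let $z\in H\setminus\{0\}$. Since $b_n(z)\to0$, it suffices to find, for infinitely many $n$, a disc of radius $b_n(z)/L$ in $B_n(z,L)\setminus\partial H$, where $L$ is independent of $z$ and $n$. There are three cases.

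\emph{Case 1: for infinitely many $n$, the point $z$ is not deep.} For such $n$, follow the gradient line of $G_n$ downwards from $z$. It reaches a point $w\in\Gamma_n$ after cylinder length at most $K$. By Koebe's theorem and~\eqref{eq:boundary}, $B_n(w,1)$ is disjoint from $H$.

\emph{Case 2: for infinitely many $n$, the point $z$ is deep and $G_n(z)\le\tau_n$.} Since $z\in D_{n+1}$, we have $\min_{\partial D_{n+1}}G_n\le G_n(z)$. So there is $y\in\partial D_{n+1}$ with $G_n(y)=G_n(z)$. By Lemma~\ref{lem:necklace}, some $f^j(y)$, $0\le j<q_{n+1}$, is within cylinder distance $C_1$ of $z$. The image under $f^j$ of the disc from~\eqref{eq:gap} is disjoint from $H$, by~\eqref{eq:invariance}. By~\eqref{eq:affine}, it contains a disc of the required size and position.

\emph{Case 3: for all large $n$, the point $z$ is deep and $G_n(z)>\tau_n$.} Then
\[
0\le G_{n+1}(z)\le G_n(z)-\tau_n+C/q_{n+1}
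\]
for large $n$, by Lemma~\ref{lem:levels}. Since $q_{n+2}\geq2q_n$, summation gives, for large $k$,
\[
S_k:=\sum_{n\geq k}\tau_n\le G_k(z)+\frac{C_2}{q_{k+1}},
\]
with $C_2$ independent of $z$ and $k$. On the other hand, if $G_k(w)>S_k$, then $G_n(w)\geq G_k(w)-S_k>0$ for all $n\geq k$, again by Lemma~\ref{lem:levels}. Hence the open neighbourhood $\{G_k>S_k\}$ of $0$ is contained in $\bigcap_nD_n=H$, and so in the interior of $H$. Follow the gradient line of $G_k$ upwards from $z$ for cylinder length $C_2+1$. The cylinder disc of radius $1$ about the endpoint lies in $\{G_k>S_k\}$, and contains a disc of the required size and position.

This proves porosity. In Case~3 the iterates of $f$ are bounded near $0$, so $0$ is a Siegel point. If $0$ is a Cremer point, then only Cases~1 and~2 occur, and the discs found there are disjoint from $H$. So $H$ has empty interior.
\end{proof}

\section{Absence of positive-area hedgehogs for rational and entire functions}

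It remains to derive~\eqref{eq:doubling} from the energy estimate.

\begin{proof}[Proof of Theorem~\ref{thm:porous}]
The statement is invariant under M\"obius changes of coordinate, up to the value of $\kappa$, so we may normalise $f$ as in Section~\ref{sec:energy}. Let $n$ be large and $q=q_{n+1}$. Apply Lemma~\ref{lem:inside}\ref{it:small} with a large fixed $t$. Together with~\eqref{eq:invariance}, it shows that $D_n\subset E$, and that $\gamma=f^{-q}$, $s\geq b_n$ and $v<\log c$ on $D_n$. So Theorem~\ref{thm:energy} applies, and $D_n\subset\Omega$. By part~\ref{it:invariant} of that theorem, there is $C_0$ such that
\begin{equation}\label{eq:vinv}
v(f^{-j}(w))\le v(w)+C_0\qquad\text{for }w\in D_n,\ 0\le j\le q.
\end{equation}

Let $y$ be deep, write $y_j=f^j(y)$ for $0\le j<q$, and set
\[
m_1=\sup_{B_n(y,8)}v,\qquad m_2=\sup_{B_n(y,16)}v,\qquad N=m_2-m_1-2C_0.
\]
We claim that $N$ is bounded above independently of $y$ and $n$. We may assume that $N\geq1$.

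The point $f^{j-q}(y)=y_j+\beta_{n+1}(y_j)$ lies in $B_n(y_j,2)$. So, by~\eqref{eq:affine},
\[
f^{j-q}(B_n(y,8))\supset B_n(y_j,4)\qquad\text{and}\qquad f^j(B_n(y,16))\subset B_n(y_j,17).
\]
By~\eqref{eq:vinv}, it follows that
\[
\sup_{B_n(y_j,4)}v\le m_1+C_0\qquad\text{and}\qquad\sup_{B_n(y_j,17)}v\geq m_2-C_0.
\]

Consider $u=\min\bigl((v-m_1-C_0)_+,N\bigr)$. It vanishes on $B_n(y_j,4)$. Since $v$ is subharmonic, $u$ takes the value $N$ on each circle $\partial B_n(y_j,r)$ with $17\le r\le20$. If $u\geq N/2$ on one of these circles, we integrate along radii. Otherwise $u$ oscillates by at least $N/2$ on each of them, and we integrate along the circles. In both cases, the Cauchy--Schwarz inequality gives
\[
\int_{B_n(y_j,20)}\lvert\nabla u\rvert^2\dA\geq N^2/C.
\]
Now sum over $j$. The discs have bounded overlap by Lemma~\ref{lem:necklace}\ref{it:overlap}, so Theorem~\ref{thm:energy}\ref{it:energy} yields
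\[
qN^2\le C\int_\Omega\lvert\nabla u\rvert^2\dA\le C(N+1)q.
\]
The factor $q$ cancels, and the claim follows.

Write $b=b_n(y)$. By the definition~\eqref{eq:v} of $v$, the claim, and Cauchy's estimate,
\[
\sup_{B_n(y,16)}\lvert\beta_{n+1}'\rvert\le e^{m_2}\le Ce^{m_1}\le C\sup_{B_n(y,8)}\Bigl(\frac{\lvert\beta_{n+1}\rvert}b+\lvert\beta_{n+1}'\rvert\Bigr)\le\frac Cb\sup_{B_n(y,9)}\lvert\beta_{n+1}\rvert.
\]
Integrating from $y$, we obtain~\eqref{eq:doubling}. So Theorem~\ref{thm:local} applies.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
After a change of coordinate, we may assume that $H\subset\C$. By Theorem~\ref{thm:porous}, no point of $\partial H\setminus\{0\}$ is a Lebesgue density point of $\partial H$. Hence $\Area(\partial H)=0$. If $0$ is a Cremer point, then $H=\partial H$, and so $\Area(H)=0$.
\end{proof}

\end{document}
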